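\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Th}{\mathrm{Th}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Least area cycles and harmonic norms]{Least Area Cycles in Thin Parts and Harmonic Norms on Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brock and Dunfield conjectured that, on a closed hyperbolic 3-manifold, the ratio of the harmonic norm to the Thurston norm grows at most like $\sqrt{\log(1/\inj)}$ as the injectivity radius tends to zero. We prove this conjecture. More precisely, on any hyperbolic 3-manifold of finite volume we compute the square of the harmonic norm from the short geodesics, up to an error bounded by an absolute multiple of the square of the Thurston norm. In dimensions four and higher we remove the injectivity radius altogether in a large range of degrees. The proofs rest on the exponential decay, at a sharp rate, of the area that a least area cycle carries deep in the thin part.
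\end{abstract}
\maketitle

\section{Introduction}

\subsection{Norms on the cohomology of hyperbolic 3-manifolds}
Let $M$ be a complete oriented hyperbolic 3-manifold of finite volume. A class $\phi\in H^1(M;\R)$ can be measured in two ways. If $\phi$ is integral, its \emph{Thurston norm} $\|\phi\|_{\Th}$ is the least value of $\sum\max\{0,-\chi(F_i)\}$ over properly embedded surfaces $\bigsqcup F_i$ dual to $\phi$. This extends to a norm on $H^1(M;\R)$ (\cite{Thu86}). The \emph{harmonic norm} $\|\phi\|_{L^2}$ is the least $L^2$-norm of a closed 1-form representing $\phi$. It is finite exactly when $\phi$ vanishes on every cusp.

The first norm is topological and the second is geometric. By Mostow rigidity both are determined by $\pi_1(M)$, and one would like to compare them. We recall what is known in three settings: closed 3-manifolds, cusped 3-manifolds, and higher dimensions.

For closed 3-manifolds the comparison goes back to Kronheimer and Mrowka (\cite{KM97}). Bergeron, \c{S}eng\"un and Venkatesh (\cite{BSV16}) used it to control regulators in their work on the growth of torsion homology. Brock and Dunfield (\cite{BD17}) then proved
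\begin{equation}\label{BD}
 \frac{\pi}{\sqrt{\vol(M)}}\,\|\phi\|_{\Th}\le\|\phi\|_{L^2}\le\frac{10\pi}{\sqrt{\inj(M)}}\,\|\phi\|_{\Th}.
\end{equation}
They showed that the power of the volume on the left is the correct one. On the right there is an exponential gap. In their examples, obtained by Dehn filling, the ratio of the norms grows only like $\sqrt{\log(1/\inj(M))}$, and they conjectured that this is the true order of growth. Han (\cite{HanB}) confirmed the conjecture for manifolds of bounded volume, with a constant depending on the volume bound.

For cusped 3-manifolds, Han (\cite{HanA}) proved a version of \eqref{BD} whose upper bound depends on the systole and on the geometry of the cusps. In higher dimensions the Thurston norm is replaced by the Gromov norm. Connell and Wang (\cite{CW22}) extended \eqref{BD} to that setting, and their upper bound also involves a negative power of the injectivity radius.

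Throughout the paper, manifolds are connected and oriented, $\sys(M)$ is the length of the shortest closed geodesic, and $\log^+=\max\{\log,0\}$. For closed $M$ we have $\sys(M)=2\inj(M)$.

\subsection{Main results}
Our main theorem identifies the part of the harmonic norm that the Thurston norm does not control.

\begin{theorem}\label{main}
There are absolute constants $\ell_0\in(0,1)$ and $C$ with the following property. Let $M$ be a complete hyperbolic 3-manifold of finite volume, and let $\Gcal$ be the set of its primitive unoriented closed geodesics $\gamma$ of length $\ell_\gamma<\ell_0$. If $\phi\in H^1(M;\R)$ vanishes on every cusp, then
\begin{equation}\label{formula}
 \Bigl|\,\|\phi\|_{L^2}^2-\pi\sum_{\gamma\in\Gcal}\frac{\phi(\gamma)^2}{\ell_\gamma}\log\frac1{\ell_\gamma}\,\Bigr|\le C\,\|\phi\|_{\Th}^2
\end{equation}
and
\begin{equation}\label{periods}
 \sum_{\gamma\in\Gcal}\frac{\phi(\gamma)^2}{\ell_\gamma}\le C\,\|\phi\|_{\Th}^2 .
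\end{equation}
\end{theorem}

Part (1) of the next statement contains the conjecture of Brock and Dunfield. Part (2) bounds the harmonic norm with no geometric input.

\begin{cor}\label{conj}
There is an absolute constant $C$ such that, for $M$ and $\phi$ as in Theorem \ref{main}:
\begin{enumerate}
\item $\|\phi\|_{L^2}\le C\sqrt{1+\log^+(1/\sys(M))}\;\|\phi\|_{\Th}$;
\item if $\phi$ is integral, then $\|\phi\|_{L^2}\le C\,\|\phi\|_{\Th}\sqrt{\log(2+\|\phi\|_{\Th})}$;
\item if $\phi(\gamma)=0$ for all $\gamma\in\Gcal$, then $\|\phi\|_{L^2}\le C\,\|\phi\|_{\Th}$.
\end{enumerate}
\end{cor}

The constants do not depend on the volume or on the cusps. Parts (1) and (2) are optimal up to the value of $C$ (see Remark \ref{sharp}).

The method works in every dimension. For $a\in H_k(M;\R)$, let $\|a\|_1$ be the \emph{Gromov norm}, the infimum of $\sum|c_i|$ over singular cycles $\sum c_i\sigma_i$ representing $a$ (\cite{Gro82}). We call a form \emph{harmonic} if it is closed and coclosed, and we set
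\[
 \|a\|_{L^2}=\sup\{\langle\omega,a\rangle\ :\ \omega\text{ is a harmonic $k$-form with }\|\omega\|_{L^2}\le1\}.
\]
For closed $M$ this is the $L^2$-norm of the harmonic form Poincar\'e dual to $a$.

\begin{theorem}\label{main2}
Let $M$ be a complete hyperbolic $n$-manifold of finite volume, $n\ge3$. Put $m=\lfloor(n+1)/2\rfloor$ if $M$ is closed, and $m=n-1$ otherwise. Let $a\in H_k(M;\R)$ with $2\le k\le n-1$.
\begin{enumerate}
\item If $2(k-1)>m$, then $\|a\|_{L^2}\le C_n\|a\|_1$.
\item If $2(k-1)=m$ and $M$ is closed, then
\[
 \|a\|_{L^2}\le C_n\sqrt{1+\log^+(1/\sys(M))}\;\|a\|_1 .
\]
\end{enumerate}
\end{theorem}

Part (1) covers codimension one for all $n\ge4$, so in codimension one the logarithm is peculiar to dimension three. For closed manifolds of dimension $n\ge5$, it covers all degrees $n/2\le k\le n-1$. We make no claim that this range of degrees is optimal.

\subsection{Outline of the proof}
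As in \cite{BSV16,BD17}, we evaluate a harmonic form on a least area cycle. The factor $\inj(M)^{-1/2}$ in \eqref{BD} comes from replacing the form by its supremum. But the form can only be large deep in the thin part, so we should ask how much area the cycle has there.

For this we use an idea of Huang and Wang (\cite{HW17}). To keep a least area surface from sinking into a cusp, they estimate the area of its deep portion from below by the co-area formula, and compare it with the area of a cap having the same boundary. Their cap lies in a cross-sectional torus, so their depth bound depends on the shape of the cusp. We take as cap the cone to the cusp point or to the core geodesic, and we make the comparison at every depth. We find that a least area $k$-cycle has at most the fraction $e^{-(k-1)s}$ of its area beyond depth $s$ (Theorem \ref{decay}). Comparison with cones is classical in $\Hy^n$ (cf.\ \cite{And82}), and other estimates for minimal surfaces in cusps and tubes can be found in \cite{CHMR17,MR20}.

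A harmonic form of unit $L^2$-norm has size $O(e^{ms/2})$ at depth $s$. Comparing the two exponents gives Theorem \ref{main2}. When they are equal, the Cauchy--Schwarz inequality produces the square root of the maximal depth, and this already proves the conjecture for closed 3-manifolds.

For Theorem \ref{main} we subtract from the harmonic form, in each tube, its average over the symmetries of the tube. The average is the model form used in the examples of \cite{BD17}, and its energy gives the sum in \eqref{formula}. We show that the remainder grows only like $e^{s/2}$, which is integrable over a least area surface.

\subsection{Organization}
In \S\ref{sec:prelim} we fix notation for the thin part and for least area cycles. In \S\ref{sec:cap} we prove the decay of area. In \S\ref{sec:forms} we study harmonic 1-forms in three-dimensional tubes and cusps. The main results are proved in \S\ref{sec:proof}.

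\section{Preliminaries}\label{sec:prelim}

Let $M=\Hy^n/\Gamma$ have finite volume, with $n\ge3$. The letters $C$ and $c$ denote positive constants that depend only on $n$ and may change from line to line.

\subsection{The thin part and the depth function}
Fix a Margulis constant $\varepsilon=\varepsilon(n)\in(0,1]$. For $x\in M$ with lift $\tilde x$, put
\[
 N(x)=\#\{g\in\Gamma:\ d(\tilde x,g\tilde x)<\varepsilon\}.
\]
The \emph{thick part} $\{N=1\}$ is compact and nonempty. Its complement, the \emph{thin part}, has finitely many components. Each of them has the form
\[
 \Bigl(\bigcup_{g\in\Gamma_0\setminus\{1\}}\{y\in\Hy^n:\ d(y,gy)<\varepsilon\}\Bigr)\Big/\,\Gamma_0 ,
\]
where the subgroup $\Gamma_0$ contains every element that moves some point of this union by less than $\varepsilon$. Either $\Gamma_0$ is generated by a loxodromic element, and the component is a \emph{tube} about a closed geodesic, its \emph{core}; or $\Gamma_0$ is parabolic and cocompact on horospheres, and the component is a \emph{cusp}. See \cite[Chapter D]{BP92}.

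The \emph{depth} of a point is
\[
 \delta(x)=\dist\bigl(x,\{N=1\}\bigr).
\]
This function is proper and 1-Lipschitz.

We need a displacement formula in a tube. The group $\Gamma_0$ lies in an abelian group $\R\times(S^1)^q$, with $q=\lfloor(n-1)/2\rfloor$, which translates along the axis and rotates $q$ orthogonal planes normal to it. Let $y\in\Hy^n$ be at distance $r$ from the axis. Let $\rho_1,\dots,\rho_q$ be the norms of its components in those planes, in the hyperboloid model. For $g=(\tau,\theta_1,\dots,\theta_q)$ with $\theta_i\in(-\pi,\pi]$ we have
\begin{equation}\label{disp}
 \cosh d(y,gy)-1=\cosh^2r\,(\cosh\tau-1)+\sum_{i=1}^q\rho_i^2(1-\cos\theta_i).
\end{equation}
Put $v_y(g)=(\tau\cosh r,\rho_1\theta_1,\dots,\rho_q\theta_q)\in\R^{q+1}$. Then
\begin{equation}\label{vy}
 |v_y(g)|\le Ce^{d(y,gy)/2},\qquad d(gy,g'y)\le|v_y(g)-v_y(g')|.
\end{equation}
The first inequality follows from \eqref{disp}. The second holds because its right side is the length of a path from $gy$ to $g'y$ in the orbit of $\R\times(S^1)^q$.

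\begin{lem}\label{count}
Let $m$ be as in Theorem \ref{main2}.
\begin{enumerate}
\item $N(x)\le Ce^{m\delta(x)}$ for all $x\in M$.
\item In a tube whose core has length $\ell$, we have $\delta\le\log(C/\ell)$.
\item If a form $\omega$ is harmonic on the ball $B(x,1/2)\subset M$, then
\[
 |\omega(x)|^2\le C\,N(x)\int_{B(x,1/2)}|\omega|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $x$ is thin. Let $y\in\Hy^n$ lie over the thick part, with $d(\tilde x,y)=\delta(x)$. As $g$ runs through the elements counted by $N(x)$, the points $gy$ are $\varepsilon$-separated and lie in $B(\tilde x,\delta(x)+1)$. Comparing volumes gives $N(x)\le Ce^{(n-1)\delta(x)}$.

If $M$ is closed, then $x$ lies in a tube, and these elements satisfy $d(y,gy)\le2\delta(x)+1$. By \eqref{vy}, the vectors $v_y(g)\in\R^{q+1}$ are $\varepsilon$-separated and have length at most $Ce^{\delta(x)}$. Since $q+1=m$, the bound follows.

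(2) By \eqref{disp}, every point of the tube satisfies $\cosh^2r\,(\cosh\ell-1)<\cosh\varepsilon-1$. So a geodesic running orthogonally away from the core leaves the tube within length $\log(C/\ell)$.

(3) Lift $\omega$ to $B(\tilde x,\varepsilon/2)\subset\Hy^n$ and apply the interior estimate for the Hodge Laplacian. If $y$ and $gy$ both lie in this ball, then $d(\tilde x,g\tilde x)<\varepsilon$. Hence the ball covers each point of $M$ at most $N(x)$ times.
\end{proof}

\subsection{Least area cycles}
By a \emph{$k$-cycle} we mean a locally integral $k$-current $S$ in $M$ with $\partial S=0$ and finite mass $\Mass(S)$. Its support need not be compact. We write $\mu_S$ for its mass measure. If a $k$-form $\omega$ is $\mu_S$-integrable, then $S(\omega)$ is defined and $|S(\omega)|\le\int|\omega|\,d\mu_S$.

\begin{Def}
Two $k$-cycles are \emph{equivalent} if they agree on all closed $k$-forms of compact support. A cycle has \emph{least area} if no equivalent cycle has smaller mass.
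\end{Def}

Every cycle is equivalent to a least area cycle. Indeed, by the compactness theorem of Federer and Fleming, a sequence of cycles of bounded mass has a subsequence converging weakly to a cycle (\cite[\S27]{Sim83}). Equivalence is preserved in the limit, and mass is lower semicontinuous. We will not need any regularity of the minimizer.

We use the co-area formula in its form for slices (\cite[4.2.1]{Fed69}, \cite[\S28]{Sim83}).

\begin{lem}\label{coarea}
Let $S$ be a cycle, let $P_s$ be its restriction to $\{\delta>s\}$, and let $A(s)=\Mass(P_s)$. For almost every $s>0$, the current $P_s$ is locally integral and $\Mass(\partial P_s)\le-A'(s)$.
\end{lem}

The Thurston norm enters only through the following standard consequence of straightening (cf.\ \cite[Chapter 6]{Thu80}).

\begin{lem}\label{straight}
Let $n=3$, and let the closed 1-form $\alpha$ represent an integral class $\phi$. There is a least area 2-cycle $S$ with $\Mass(S)\le4\pi\|\phi\|_{\Th}$ such that
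\begin{equation}\label{dual}
 S(\sigma)=\int_M\alpha\wedge\sigma
\end{equation}
for every closed 2-form $\sigma$ of compact support.
\end{lem}

\begin{proof}
Take a norm-minimizing surface dual to $\phi$ in a compact core of $M$, and extend it vertically through the cusps. Spheres, disks, annuli and tori in the core are null-homologous relative to the boundary, so we discard such components.

Triangulate each remaining component $F$ with one finite vertex and with ideal vertices at the punctures, so that no edge has two ideal endpoints. There are $2+2|\chi(F)|\le4|\chi(F)|$ triangles. Straightening them is a proper homotopy, and a geodesic triangle has area at most $\pi$. We obtain a cycle of mass at most $4\pi\|\phi\|_{\Th}$ that satisfies \eqref{dual}. Any equivalent least area cycle has the required properties.
\end{proof}

\section{Capping Off Cycles in the Thin Part}\label{sec:cap}

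In this section $2\le k\le n-1$. We first construct the caps, and then compare a least area cycle with them.

\subsection{Conical caps}

\begin{lem}\label{cone}
Let $P$ be a locally integral $k$-current with $\Mass(P)+\Mass(\partial P)<\infty$, supported in $\{\delta\ge s\}$ for some $s>0$. There is a locally integral current $W$ such that
\[
 \Mass(P+\partial W)\le\frac{1}{k-1}\,\Mass(\partial P).
\]
\end{lem}

\begin{proof}
We treat each component of the thin part separately.

In a cusp, let $f_t$ move each point a distance $t$ towards the parabolic fixed point. The map $f(t,x)=f_t(x)$ is proper on $[0,\infty)\times\operatorname{spt}P$. Put $W=f_\#([0,\infty)\times P)$. By the homotopy formula,
\begin{equation}\label{homotopy}
 P+\partial W=-f_\#\bigl([0,\infty)\times\partial P\bigr).
\end{equation}
The vector $\partial_tf$ is a unit normal to the horospheres, and $f_t$ scales them by $e^{-t}$. So for a unit simple $(k-1)$-vector $\xi$ we have $|\partial_tf\wedge df_t(\xi)|\le e^{-(k-1)t}$. Integration in $t$ gives the claim.

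In a tube, let $f_t$ move each point a distance $t$ towards the core, stopping when it gets there. Choose $t_0$ so that $f_{t_0}$ maps the tube into the core, and put $W=f_\#([0,t_0]\times P)$. Since $k\ge2$, we have $(f_{t_0})_\#P=0$. Thus \eqref{homotopy} holds with $[0,t_0]$ in place of $[0,\infty)$.

In Fermi coordinates about the axis, the metric is
\[
 dr^2+\sinh^2r\,g_{S^{n-2}}+\cosh^2r\,dz^2 .
\]
Moving from radius $r$ to radius $\rho<r$ scales the $z$-direction by $\cosh\rho/\cosh r$, and the spherical directions by the smaller factor $\sinh\rho/\sinh r$. Therefore
\[
 \int_0^{t_0}|\partial_tf\wedge df_t(\xi)|\,dt
 \le\int_0^r\frac{\cosh\rho}{\cosh r}\Bigl(\frac{\sinh\rho}{\sinh r}\Bigr)^{k-2}d\rho
 =\frac{\tanh r}{k-1}\le\frac1{k-1}.\qedhere
\]
\end{proof}

\subsection{Decay of area}

\begin{theorem}\label{decay}
If $S$ is a least area $k$-cycle, then
\[
 \mu_S\{\delta\ge s\}\le e^{-(k-1)s}\,\Mass(S)\qquad\text{for all }s\ge0 .
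\]
Consequently, for $0\le\theta<k-1$,
\begin{equation}\label{moment}
 \int e^{\theta\delta}\,d\mu_S\le\frac{k-1}{k-1-\theta}\,\Mass(S).
\end{equation}
\end{theorem}

\begin{proof}
Let $P_s$ and $A(s)$ be as in Lemma \ref{coarea}. For almost every $s>0$, apply Lemma \ref{cone} to $P_s$. The cycle
\[
 S+\partial W=(S-P_s)+(P_s+\partial W)
\]
is equivalent to $S$, and $\Mass(S-P_s)=\Mass(S)-A(s)$. Since $S$ has least area,
\[
 A(s)\le\Mass(P_s+\partial W)\le\frac{\Mass(\partial P_s)}{k-1}\le-\frac{A'(s)}{k-1}.
\]
On the interval where $A>0$, the function $\log A$ is nonincreasing, and its derivative is at most $-(k-1)$ almost everywhere. Hence $A(s)\le e^{-(k-1)s}\Mass(S)$. The bound for $\{\delta\ge s\}$ follows by approaching $s$ from below. Finally,
\[
 \int e^{\theta\delta}\,d\mu_S=\Mass(S)+\theta\int_0^\infty e^{\theta s}A(s)\,ds,
\]
which gives \eqref{moment}.
\end{proof}

A least area cycle may run out a cusp. The next lemma lets us integrate by parts there. It is trivial when $M$ is closed.

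\begin{lem}\label{stokes}
Let $\omega$ be a smooth closed $k$-form that is harmonic outside a compact set. Suppose that $e^{-\theta\delta}|\omega|$ is bounded for some $\theta\in[0,k-1)$. Then $\omega=\sigma+d\eta$, where $\sigma$ is closed with compact support and $e^{-\theta\delta}(|\eta|+|d\eta|)$ is bounded. Moreover $S(\omega)=S(\sigma)$ for every least area $k$-cycle $S$.
\end{lem}

\begin{proof}
In this proof the bounds may depend on $M$ and $\omega$. Each end of $M$ has a neighborhood $E\times[0,\infty)$ with metric $e^{-2h}g_E+dh^2$, where $E$ is a closed flat manifold. On it, $\delta-h$ is bounded. By interior estimates in $\Hy^n$, each covariant derivative of $\omega$ is also $O(e^{\theta h})$.

Let $f_t$ be translation by $t$ in the variable $h$, and put
\[
 \eta_0=-\int_0^\infty f_t^*(\iota_{\partial_h}\omega)\,dt .
\]
The integrand and the form $f_t^*\omega$ are both $O(e^{\theta h}e^{(\theta-k+1)t})$, and so are their derivatives. Hence $\eta_0$ is smooth, $\eta_0=O(e^{\theta h})$, and $d\eta_0=\omega$ by Cartan's formula. Multiply $\eta_0$ by a cut-off function equal to $0$ for $h\le1$ and to $1$ for $h\ge2$. Doing this in each end defines $\eta$, and we put $\sigma=\omega-d\eta$.

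Choose compactly supported smooth functions $\psi_j\colon M\to[0,1]$ with $|d\psi_j|\le2$ and $\psi_j=1$ on $\{\delta\le j\}$. Then $S(d(\psi_j\eta))=0$. By \eqref{moment} and dominated convergence, $S(d\eta)=0$.
\end{proof}

\section{Averaging Harmonic Forms in Tubes and Cusps}\label{sec:forms}

In this section $n=3$, so that $m=2$. Let $\phi\in H^1(M;\R)$ vanish on every cusp. The closed $L^2$ forms representing $\phi$ make up a nonempty closed affine subspace of $L^2$. Let $\alpha$ be its element of least norm. It is orthogonal to $dC_c^\infty(M)$, hence smooth and harmonic, and $\|\alpha\|_{L^2}=\|\phi\|_{L^2}$.

\subsection{The invariant part}\label{sub:inv}
In dimension three, the tube about a geodesic $\gamma$ of length $\ell_\gamma<\varepsilon$ is a metric neighborhood of some radius $R_\gamma$. Its metric is
\[
 dr^2+\sinh^2r\,d\vartheta^2+\cosh^2r\,dz^2,\qquad\text{and}\quad\delta=R_\gamma-r .
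\]
A cusp is $T^2\times(0,\infty)$ with metric $e^{-2\delta}g_{T^2}+d\delta^2$.

On $\gamma$ we have $N\ge\varepsilon/\ell_\gamma$, so Lemma \ref{count}(1) gives
\begin{equation}\label{radius}
 1/\ell_\gamma\le Ce^{2R_\gamma}.
\end{equation}
We fix $\ell_0\in(0,\varepsilon)$ so small that $\ell_\gamma<\ell_0$ implies $R_\gamma\ge4$. This is the constant in Theorem \ref{main}. Let $U$ be the union of the cusps and of the tubes about the geodesics in $\Gcal$. By Lemma \ref{count}(2),
\begin{equation}\label{outside}
 \delta\le C\quad\text{on }M\setminus U .
\end{equation}

A 2-torus acts isometrically on each component $V$ of $U$, and its orbits are the level sets of $\delta$. Let $\alpha_V$ be the average of $\alpha|_V$ under this action.

\begin{lem}\label{average}
If $V$ is a cusp, then $\alpha_V=0$. If $V$ is the tube about $\gamma$, oriented by $z$, then
\begin{equation}\label{model}
 \alpha_V=\frac{\phi(\gamma)}{\ell_\gamma}\,dz,\qquad
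 \int_{\{r\le\rho\}}|\alpha_V|^2=\frac{2\pi\phi(\gamma)^2}{\ell_\gamma}\log\cosh\rho .
\end{equation}
In both cases $\alpha-\alpha_V=du$ on $V$, where $u$ is a harmonic function with mean zero on every orbit.
\end{lem}

\begin{proof}
The form $\alpha_V$ is invariant and harmonic, and it has the same periods as $\alpha$.

In a cusp the periods vanish, so $\alpha_V=b(\delta)\,d\delta$. As it is coclosed, $b$ is a multiple of $e^{2\delta}$. As it lies in $L^2$, this multiple is zero.

In a tube, $\alpha_V=a_1\,dz+a_2\,d\vartheta+b(r)\,dr$ with constants $a_1,a_2$. The periods on the meridian and on the core give $a_2=0$ and $a_1=\phi(\gamma)/\ell_\gamma$. The flux through each torus $\{r=\rho\}$ vanishes, so $b=0$. The integral in \eqref{model} follows because $|dz|=1/\cosh r$ and the torus of radius $r$ has area $2\pi\ell_\gamma\sinh r\cosh r$.

Finally, $\alpha-\alpha_V$ has no periods in $V$, so it equals $du$ with $u$ harmonic. The average of $u$ has zero differential, and we subtract this constant.
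\end{proof}

Define $\beta=\alpha-\alpha_V$ on each component $V$ of $U$, and $\beta=\alpha$ on $M\setminus U$. Averaging is an orthogonal projection on each orbit, so
\begin{equation}\label{pythagoras}
 \|\phi\|_{L^2}^2=\|\beta\|_{L^2}^2+2\pi\sum_{\gamma\in\Gcal}\frac{\phi(\gamma)^2}{\ell_\gamma}\log\cosh R_\gamma .
\end{equation}

\subsection{The remainder}
Lemma \ref{count} allows a harmonic form to grow like $e^{\delta}$. For $\beta$ we can halve the exponent. As long as the level tori are short in only one direction, $N$ grows like $e^\delta$. Once they are short in both directions, the energy of $u$ decays quickly.

\begin{pro}\label{remainder}
If $x\in U$ and $\delta(x)\ge1$, then $|\beta(x)|\le Ce^{\delta(x)/2}\|\beta\|_{L^2}$.
\end{pro}

\begin{proof}
Let $V$ be the component of $U$ containing $x$. Let $R$ be its radius, with $R=\infty$ for a cusp. For $0\le t<R$, let $T_t\subset\overline V$ be the flat torus at depth $t$, and let $\lambda_1(t)\le\lambda_2(t)$ be the successive minima of its lattice.

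A nonzero lattice vector of $T_0$ either represents a nontrivial element of $\Gamma$ based at a thick point, or is a multiple of the meridian, which has length $2\pi\sinh R$. Hence $\lambda_1(0)\ge\varepsilon$. From the form of the metric, each $\lambda_i$ is continuous and nonincreasing, and
\[
 \lambda_i(t')\ge c\,e^{-(t'-t)}\lambda_i(t)\qquad\text{for }0\le t\le t'\le R-1 .
\]
Let $s_0$ be the largest $t\in[0,R-1]$ with $\lambda_2(t)\ge\varepsilon$. Then
\begin{equation}\label{minima}
 \lambda_1(t)\ge ce^{-t},\qquad\lambda_2(t)\ge ce^{-\max\{t-s_0,0\}}\qquad\text{for }0\le t\le R-1 .
\end{equation}

\textbf{Step 1: counting.} Put $s=\delta(x)$ and $t=\min\{s,R-1\}$. Choose $y\in\Hy^3$ over $T_t$, on the radial geodesic through $\tilde x$, with $d(\tilde x,y)\le1$. Each element counted by $N(x)$ moves $y$ by less than $3$. It therefore determines a lattice vector of $T_t$ of length at most $C$. In a tube this is $v_y(g)$, and we use \eqref{vy}. In a cusp it is the translation vector, which has length $2\sinh(d(y,gy)/2)$. Distinct elements give distinct vectors.

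A planar lattice has a basis of lengths $\lambda_1,\lambda_2$ making an angle between $\pi/3$ and $2\pi/3$. So by \eqref{minima},
\begin{equation}\label{bettercount}
 N(x)\le C\Bigl(1+\frac1{\lambda_1(t)}\Bigr)\Bigl(1+\frac1{\lambda_2(t)}\Bigr)\le Ce^{s+\max\{s-s_0,0\}} .
\end{equation}
Let $E(t)=\int_{V\cap\{\delta>t\}}|du|^2$, with $u$ as in Lemma \ref{average}. Lemma \ref{count}(3) gives
\begin{equation}\label{pointwise}
 |\beta(x)|^2\le C\,N(x)\,E(s-1).
\end{equation}
If $s\le s_0+1$, these two inequalities prove the proposition.

\textbf{Step 2: decay of energy.} Suppose that $s>s_0+1$. Then $s_0<R-1$, and for $s_0<t<R$ the torus $T_t$ has diameter at most $\lambda_2(t)<\varepsilon\le1$. Every nonzero vector of the dual lattice then has length at least $1/2$. So the first nonzero eigenvalue of $T_t$ is at least $\pi^2$. Since $u$ has mean zero on $T_t$,
\[
 \Bigl|\int_{T_t}u\,\partial_\nu u\Bigr|
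 \le\frac1\pi\|\nabla^{T_t}u\|_{L^2(T_t)}\|\partial_\nu u\|_{L^2(T_t)}
 \le\frac1{2\pi}\int_{T_t}|du|^2=-\frac{E'(t)}{2\pi}.
\]
By Green's formula the left side equals $E(t)$. In a cusp there is no contribution from infinity, because the same inequality bounds the boundary term by the integrable function $-E'$. Thus $E'\le-2\pi E$ on $(s_0,R)$, and
\[
 E(s-1)\le e^{-2\pi(s-1-s_0)}\|\beta\|_{L^2}^2 .
\]
Together with \eqref{bettercount} and \eqref{pointwise}, this gives $|\beta(x)|^2\le Ce^s\|\beta\|_{L^2}^2$.
\end{proof}

\section{Proof of Main Results}\label{sec:proof}

\subsection{The estimate in all dimensions}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
Let $\omega$ be a harmonic $k$-form with $\|\omega\|_{L^2}\le1$. Let $Z$ be a compactly supported $k$-cycle, and let $S$ be a least area cycle equivalent to it. We first bound $Z(\omega)$ in terms of $\Mass(Z)$.

\textbf{Case I}: $2(k-1)>m$. By Lemma \ref{count}, $|\omega|\le Ce^{m\delta/2}$. Write $\omega=\sigma+d\eta$ as in Lemma \ref{stokes}. Then $Z(\omega)=Z(\sigma)=S(\sigma)=S(\omega)$, and \eqref{moment} gives
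\[
 |Z(\omega)|\le C\,\Mass(S)\le C\,\Mass(Z).
\]

\textbf{Case II}: $2(k-1)=m$ and $M$ is closed. Let $D=\max\delta$. By Lemma \ref{count}(2), $D\le C+\log^+(1/\sys(M))$. For each integer $0\le j\le D$, let $b_j$ be the $L^2$-norm of $\omega$ on $\{j-1<\delta<j+2\}$. Then $\sum b_j^2\le3$.

On the layer $\{j\le\delta<j+1\}$, Lemma \ref{count} gives $|\omega|\le Ce^{(k-1)j}b_j$. By Theorem \ref{decay}, this layer has $\mu_S$-measure at most $e^{-(k-1)j}\Mass(S)$. Hence
\[
 |Z(\omega)|=|S(\omega)|\le C\,\Mass(S)\sum_{0\le j\le D}b_j\le C\sqrt{D+1}\;\Mass(Z).
\]

Now represent $a$ by a real singular cycle $\sum c_i\sigma_i$. Straightening does not change the class or increase $\sum|c_i|$, so we may assume that the $\sigma_i$ are geodesic simplices. Each has volume at most $\pi/(k-1)!$ (\cite[\S6.1]{Thu80}). If the $c_i$ are integers, the cycle defines a current $Z$ with $\Mass(Z)\le\pi\sum|c_i|$, and the bounds above apply. They extend to rational coefficients by homogeneity. They extend to real coefficients by continuity, because the cycles formed from the given simplices make up a rational subspace. Taking the supremum over $\omega$ and the infimum over cycles finishes the proof.
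\end{proof}

\subsection{Surfaces crossing a tube}
We return to dimension three and to the notation of \S\ref{sec:forms}. Assume that $\phi$ is integral, and let $S$ be the cycle from Lemma \ref{straight}. We show that, in the tube about $\gamma$, it has at least the area of $|\phi(\gamma)|$ meridian disks.

\begin{lem}\label{meridian}
We have $\sum_{\gamma\in\Gcal}|\phi(\gamma)|\,e^{R_\gamma}\le C\,\Mass(S)$. Consequently,
\begin{equation}\label{squares}
 \sum_{\gamma\in\Gcal}\frac{\phi(\gamma)^2}{\ell_\gamma}\le C\sum_{\gamma\in\Gcal}\phi(\gamma)^2e^{2R_\gamma}\le C\,\Mass(S)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $V$ be the tube about $\gamma$. Let $\psi(r)$ be smooth with values in $[0,1]$, equal to $1$ near $r=0$ and to $0$ near $r=R_\gamma$. The form $\sigma=\psi(r)\sinh r\,dr\wedge d\vartheta$ is smooth, closed, invariant and compactly supported in $V$, and $|\sigma|\le1$. By \eqref{dual} and \eqref{model},
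\[
 \mu_S(V)\ge|S(\sigma)|=\Bigl|\int_V\alpha_V\wedge\sigma\Bigr|=2\pi|\phi(\gamma)|\int_0^{R_\gamma}\psi(r)\sinh r\,dr .
\]
Letting $\psi$ increase to $1$, we get $\mu_S(V)\ge2\pi|\phi(\gamma)|(\cosh R_\gamma-1)$. The tubes are disjoint and $R_\gamma\ge4$, so the first assertion follows. Squaring it and using \eqref{radius} gives \eqref{squares}.
\end{proof}

\subsection{Completing the proof}

\begin{pro}\label{betabound}
We have $\|\beta\|_{L^2}\le C\,\Mass(S)$.
\end{pro}

\begin{proof}
Fix a smooth function $\zeta\colon\R\to[0,1]$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Put
\[
 \omega=*\alpha-\sum_V\zeta(\delta)\,{*\alpha_V},
\]
where the sum is over the tubes in $U$. Since $*dz=\tanh r\,dr\wedge d\vartheta$, each term of the sum is a smooth closed form of compact support. So $\omega$ is closed, and it is harmonic outside a compact set. We claim that
\begin{equation}\label{omegabound}
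 |\omega|\le C\bigl(\|\beta\|_{L^2}+\Mass(S)\bigr)e^{\delta/2}\quad\text{on }M .
\end{equation}

On $U\cap\{\delta\ge1\}$ we have $\omega=*\beta$, and the claim is Proposition \ref{remainder}. Let $x$ be any other point. Then $N(x)\le C$ by \eqref{outside} and Lemma \ref{count}(1), and the ball $B(x,1/2)$ misses $U\cap\{\delta\ge2\}$. By \eqref{model}, the integral of $|\alpha_V|^2$ over the part of the tube where $\delta\le2$ is at most $4\pi\phi(\gamma)^2/\ell_\gamma$. Lemma \ref{count}(3) and \eqref{squares} now give
\[
 |\alpha(x)|^2\le C\Bigl(\|\beta\|_{L^2}^2+\sum_{\gamma\in\Gcal}\frac{\phi(\gamma)^2}{\ell_\gamma}\Bigr)\le C\bigl(\|\beta\|_{L^2}^2+\Mass(S)^2\bigr).
\]
If $x$ lies in the tube $V$ about some $\gamma\in\Gcal$, then $r>R_\gamma-1$ at $x$. By \eqref{radius} and Lemma \ref{meridian},
\[
 |\alpha_V(x)|=\frac{|\phi(\gamma)|}{\ell_\gamma\cosh r}\le C|\phi(\gamma)|e^{R_\gamma}\le C\,\Mass(S).
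\]
This proves \eqref{omegabound}.

Write $\omega=\sigma+d\eta$ by Lemma \ref{stokes}, with $k=2$ and $\theta=1/2$. In the cusps, $\alpha$, $\eta$ and $d\eta$ are all $O(e^{\delta/2})$, while the level tori have area $O(e^{-2\delta})$. Stokes' theorem therefore gives $\int_M\alpha\wedge d\eta=0$. Using \eqref{dual} and then \eqref{pythagoras}, we find
\[
 S(\omega)=S(\sigma)=\int_M\alpha\wedge\omega
 =\|\alpha\|_{L^2}^2-\sum_V\int_V\zeta(\delta)|\alpha_V|^2\ge\|\beta\|_{L^2}^2 .
\]
On the other hand, \eqref{omegabound} and \eqref{moment} give
\[
 S(\omega)\le C\bigl(\|\beta\|_{L^2}+\Mass(S)\bigr)\Mass(S).
\]
The proposition follows from these two inequalities.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The classes vanishing on the cusps form a rational subspace of $H^1(M;\R)$. On it, both sides of \eqref{formula} and of \eqref{periods} are continuous and homogeneous of degree two. So we may assume that $\phi$ is integral. Since $\Mass(S)\le4\pi\|\phi\|_{\Th}$, inequality \eqref{periods} follows from \eqref{squares}.

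For $\gamma\in\Gcal$ put $w_\gamma=\ell_\gamma\cosh^2R_\gamma$. By \eqref{pythagoras},
\[
 \|\phi\|_{L^2}^2-\pi\sum_{\gamma\in\Gcal}\frac{\phi(\gamma)^2}{\ell_\gamma}\log\frac1{\ell_\gamma}
 =\|\beta\|_{L^2}^2+\pi\sum_{\gamma\in\Gcal}\frac{\phi(\gamma)^2}{\ell_\gamma}\log w_\gamma .
\]
By \eqref{radius} we have $w_\gamma\ge c$, and hence $|\log w_\gamma|\le Cw_\gamma\le C\ell_\gamma e^{2R_\gamma}$. By \eqref{squares} and Proposition \ref{betabound}, the right side is at most $C\,\Mass(S)^2\le C\|\phi\|_{\Th}^2$ in absolute value. This is \eqref{formula}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{conj}}]
Part (3) is immediate from \eqref{formula}. For the other parts we may therefore assume that $\phi(\gamma)\ne0$ for some $\gamma\in\Gcal$. Let $\ell$ be the least length of such a geodesic. Then \eqref{formula} and \eqref{periods} give
\[
 \|\phi\|_{L^2}^2\le C\bigl(1+\log(1/\ell)\bigr)\|\phi\|_{\Th}^2 .
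\]
Since $\ell\ge\sys(M)$, this proves (1). If $\phi$ is integral, then \eqref{periods} gives $1/\ell\le C\|\phi\|_{\Th}^2$, which proves (2).
\end{proof}

\begin{remark}\label{sharp}
Dehn fillings like those in \cite{BD17} show that parts (1) and (2) of Corollary \ref{conj} are optimal. Take a hyperbolic two-component link in $S^3$ with nonzero linking number. Let $\phi_j$ be the class on its exterior that takes the values $j$ and $j+1$ on the two meridians. On each boundary torus, the kernel of $\phi_j$ is generated by a slope of length comparable to $j$.

Filling both slopes gives, for large $j$, a closed hyperbolic manifold $M_j$ to which $\phi_j$ extends. The two cores are its shortest geodesics, their lengths are comparable to $j^{-2}$ (\cite{NZ85}), and $\phi_j$ is a nonzero integer on each of them. Capping a dual surface in the exterior with disks gives $\|\phi_j\|_{\Th}=O(j)$, and \eqref{periods} shows that $\|\phi_j\|_{\Th}$ is comparable to $j$. By Theorem \ref{main}, $\|\phi_j\|_{L^2}$ is comparable to $j\sqrt{\log j}$.
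\end{remark}

\end{document}
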